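\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{remk}[equation]{Remark}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ord}{ord}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\CC{\mathbb{C}}
\newcommand\kb{\overline{k}}
\newcommand\Ob{\overline{O}}
\newcommand\hh{\hat h}
\newcommand\cA{\mathcal{A}}
\newcommand\cC{\mathcal{C}}
\newcommand\cD{\mathcal{D}}
\newcommand\cF{\mathcal{F}}
\newcommand\cG{\mathcal{G}}
\newcommand\cL{\mathcal{L}}
\newcommand\cR{\mathcal{R}}
\newcommand\cS{\mathcal{S}}
\newcommand\cU{\mathcal{U}}
\newcommand\bx{\mathbf{x}}

\begin{document}
\title{Hilbert irreducibility at division points of abelian varieties}
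\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On an abelian variety over a number field, we show that the division points of bounded height which lift to a ramified cover over the field of all division points lie in finitely many proper cosets. This proves an extension, from torsion points to groups of finite rank, of a conjecture of Zannier.
\end{abstract}
\maketitle

Let $A$ be an abelian variety over a number field $k$, and let $\hh$ be the N\'eron--Tate height of a symmetric ample line bundle. A \emph{cover} of $A$ is a finite surjective morphism $\pi:Y\to A$ with $Y$ normal and geometrically integral. It is \emph{ramified} if it is not \'etale. The group of \emph{division points} of $A$ is
$$\Gamma_A:=\{x\in A(\kb)\mid nx\in A(k)\text{ for some }n\geq1\}.$$
Every subgroup of $A(\kb)$ of finite rank lies in $\Gamma_A$ once $k$ is large enough. We fix a second abelian variety $A'$ over $k$, possibly zero, and put
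$$k_\infty:=k^{\mathrm{ab}}(\Gamma_A,\Gamma_{A'}).$$
We say that a point $x\in\Gamma_A$ \emph{lifts} if $x\in\pi(Y(k_\infty))$.

Our aim is an analogue, for division points and the field $k_\infty$, of the following theorem on roots of unity.

\begin{theorem}[Dvornicich--Zannier \cite{DZ}]
Let $\pi:Y\dashrightarrow\mathbf G_m^n$ be a dominant map of finite degree over $k$. If a Zariski dense set of torsion points lifts to $Y(k(\mu_\infty))$, then $\pi$ is birational to an isogeny.
\end{theorem}

Zannier \cite[\S2]{Za} conjectured the same statement for the torsion points of $A$ and the field $k(A_{\mathrm{tors}})$, and observed that it implies the Manin--Mumford conjecture for curves. Corvaja, Demeio, Javanpeykar, Lombardo and Zannier \cite{CDJLZ} proved an irreducibility theorem for $A$ over $k$ itself. Bary-Soroker, Fehm and Petersen \cite{BFP} proved the weak Hilbert property for elliptic curves over $\QQ$ after base change to torsion fields. Both papers produce some points that do not lift. We treat the counterpart of Zannier's problem for groups of finite rank, and show that almost all points of bounded height fail to lift.

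\begin{theorem}\label{t.main}
Let $\pi:Y\to A$ be a ramified cover and let $H\geq0$. The points $x\in\Gamma_A$ with $\hh(x)\leq H$ that lift lie in a finite union of translates of proper abelian subvarieties.
\end{theorem}

\begin{corollary}\label{c.irred}
Let $\pi:Y\to A$ be a cover with no non-trivial \'etale subcover over $\kb$, and let $H\geq 0$. Then $\pi^{-1}(x)$ is irreducible over $k_\infty$ for all $x\in\Gamma_A$ with $\hh(x)\leq H$ outside a finite union of translates of proper abelian subvarieties.
\end{corollary}

Note that, for large $H$, the points of height at most $H$ represent every class of $\Gamma_A/A(k)$. The case $H=0$ contains Zannier's conjecture, with $k(A_{\mathrm{tors}})$ replaced by the larger field $k_\infty$.

Theorem~\ref{t.main} follows from an inequality between the height and the degree of a point that lifts.

\begin{theorem}\label{t.height}
Let $A\neq0$ and let $\pi:Y\to A$ be a cover with $Y$ of general type. There is a constant $C$ such that
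$$\log[k(x):k]\leq C\,(\hh(x)+1)$$
for every $x\in\Gamma_A$ that lifts, outside a proper closed subset of $A$.
\end{theorem}

Section~\ref{s.red} deduces Theorem~\ref{t.main} from Theorem~\ref{t.height}. In Section~\ref{s.gal} we use a Frobenius element with connected Frobenius torus to show that a division point is highly ramified in every tangent direction, unless a small endomorphism makes it rational. In Section~\ref{s.aux} we use Galois homotheties to turn one lift into many independent algebraic functions. Section~\ref{s.loc} plays the two against each other through the product formula.

\begin{remk}
We do not remove the height bound from Theorem~\ref{t.main}. Without it the statement would include the non-density of $Y(k)$, an open case of the Bombieri--Lang conjecture.

Several ideas come from elsewhere. Homotheties were brought to these questions by Lang, and applied to division points by Hindry \cite{Hi}. Characteristic polynomials of Frobenius are used on torsion points by Hrushovski \cite{Hr}. The differentials of Section~\ref{s.gal} are Fontaine's \cite{Fo}. Lemma~\ref{l.space} is modelled on Shidlovsky's lemma, and the last step is a form of Bost's slope inequality \cite{Bost}. Calegari, Dimitrov and Tang \cite{CDT} also reach a contradiction by pulling one algebraic function back along many maps.
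\end{remk}

\section{Theorem~\ref{t.height} implies Theorem~\ref{t.main}}\label{s.red}

Throughout, $q=\deg\pi$. We may replace $k$ by a finite extension, since this enlarges both $\Gamma_A$ and $k_\infty$. By the Mordell--Lang theorem \cite{Fa94,Hi}, the Zariski closure of any subset of $\Gamma_A$ is a finite union of translates of abelian subvarieties. So only non-density has to be proved.

\begin{proof}[Proof of Theorem~\ref{t.main} assuming Theorem~\ref{t.height}]
We use induction on $\dim A$, for all $A'$ at once. If $Y$ is of general type, Theorem~\ref{t.height} and Northcott's theorem give the result.

Otherwise, by \cite[Theorem 13]{Ka}, there is an abelian subvariety $A_0\neq0$ such that the preimage of a general coset of $A_0$ is \'etale over that coset. So the branch divisor is stable under $A_0$. Choose a complement $A_1\subset A$, and pull $Y$ back along the isogeny $A_0\times A_1\to A$, $(u_0,u_1)\mapsto q!\,u_0+u_1$. The result is \'etale over $A_0\times U$ for a dense open $U\subset A_1$, and $\pi_1(A_0)$ acts trivially on its fibres. After enlarging $k$, it is therefore $A_0\times Y_1$, where $Y_1$ is a disjoint union of covers of $A_1$. These covers are ramified, because each component of $A_0\times Y_1$ is \'etale and surjective over $Y$.

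If $x$ lifts, its preimages in $A_0\times A_1$ are division points of bounded height that lift to $A_0\times Y_1$ over $k_\infty$. By induction, with $A\times A'$ in place of $A'$, their projections to $A_1$ are not dense.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c.irred}]
We argue as in \cite[Theorem 2.1]{Za}. Enlarge $k$ so that the geometric Galois closure $\tilde Y\to A$ and its automorphisms are defined over $k$. A point $x$ off the branch locus, with decomposition group $D$ over $k_\infty$, lifts to $\tilde Y/D$. By Theorem~\ref{t.main}, outside a non-dense set of $x$ the cover $\tilde Y/D$ is \'etale. Then $D$ contains the normal subgroup generated by inertia, which is transitive on the fibre of $\pi$ by hypothesis.
\end{proof}

\section{Galois representations and differentials of division points}\label{s.gal}

Let $B$ be an abelian variety over $k$ of dimension $e>0$, whose geometric endomorphisms and $3$-torsion points are defined over $k$. Constants in this section depend only on $B$ and $k$. We write $\Gal(k)=\Gal(\kb/k)$ and $\omega=H^0(B,\Omega^1)$, and we fix norms $\|\cdot\|$ on groups of homomorphisms. A sum $\sum_w$ runs over the places of a large enough number field $L$, with weights $[L_w:\QQ_w]/[L:\QQ]$. The absolute values extend the usual ones on $\QQ$.

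Let $v$ be a finite place of $k$ above $\ell$, let $\Ob$ be the ring of integers of $\kb_v$, and put $\Omega_v=\Omega^1_{\Ob/O_v}$. By \cite{Fo}, this module is isomorphic to $\kb_v/\Ob$, and is the union of the modules $\Omega^1_{O_w/O_v}\otimes\Ob$ for finite extensions $O_w$. Fix a flat projective model $\mathcal B$ of $B$ over $O_k$. A point $z\in B(\kb_v)=\mathcal B(\Ob)$ pulls a form $\xi$ on $\mathcal B$ back to $z^*\xi\in\Omega_v$.

We fix an $\End(B)$-stable $O_k$-lattice $\Lambda\subset\omega$, lifted to $H^0(\mathcal B,\Omega^1)$, on which
$$(z+z')^*\xi=z^*\xi+z'^*\xi,\qquad(\psi z)^*\xi=z^*(\psi^*\xi)\quad(\psi\in\End B).$$
A sufficiently divisible multiple of any stable lattice will do. Indeed, the corresponding identities of forms hold up to torsion on the closures of the graphs of addition and of generators of $\End B$.

For a finite place $w$ and a finite set $S\subset\Gamma_B$, let $\|\cdot\|_w$ and $\|\cdot\|_{S,w}$ be the norms on $\omega\otimes\kb_v$ whose unit balls are
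$$\Lambda\otimes\Ob\qquad\text{and}\qquad\{\xi\in\Lambda\otimes\Ob\mid z^*\xi=0\text{ for all }z\in S\}.$$
At infinite places both denote fixed Hermitian norms. For $0\neq\xi\in\omega\otimes\kb$ put
$$h(\xi)=\sum_w\log\|\xi\|_w,\qquad h_S(\xi)=\sum_w\log\|\xi\|_{S,w}.$$
We scale the Hermitian norms so that $h\geq1$.

\begin{theorem}\label{t.conormal}
Let $z\in\Gamma_B$ have order $N$ modulo $B(k)$, and let $0\neq\xi\in\omega\otimes\kb$. There is a non-zero $\psi\in\End B$ with $\psi z\in B(k)$ and
$$\log\|\psi\|\ll h_z(\xi)+\log\log3N.$$
\end{theorem}

Fix $\xi$. Write $o_w(S)=\log(\|\xi\|_{S,w}/\|\xi\|_w)\geq0$ and $o(S)=\sum_wo_w(S)$, so that $h_S(\xi)=h(\xi)+o(S)$. For $w\mid\ell$ we have
$$o_w(z\pm z')\leq\max(o_w(z),o_w(z')),\qquad o_w(\ell z)=\max(0,o_w(z)-\log\ell).$$
Also $o_w$ vanishes on $B(k)$. So $o_w(z)$ depends only on the $\ell$-primary part of the class of $z$ in $\Gamma_B/B(k)$.

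\begin{lemma}\label{l.frob}
For infinitely many primes $p$ there is a conjugacy class $\cC\subset\Gal(k)$ with the following properties.
\begin{enumerate}
\item On the torsion of order prime to $p$, the elements of $\cC$ are killed by a monic $\chi\in\ZZ[X]$. The roots of $(X-1)\chi$ are simple and non-zero, and no quotient of two distinct roots is a root of unity.
\item For $\ell\neq p$, the $\ZZ_\ell$-algebra generated by $\cC$ in $\End(T_\ell B)$ has finite index in the algebra $\mathfrak A_\ell$ generated by $\Gal(k)$. The index is $1$ for almost all $\ell$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $F$ be a number field splitting $\End(B)\otimes\QQ$, and take a primitive idempotent in each simple factor of $\End(B)\otimes F$. At each finite place of $F$, these idempotents cut out representations $V_i$ from $T_\ell B\otimes\overline{\QQ}_\ell$. By Faltings \cite{Fa83}, the $V_i$ are irreducible and pairwise non-isomorphic on every open subgroup. By Masser and W\"ustholz \cite{MW}, if $\ell$ is large and $[k':k]\leq2e$, then $B[\ell]$ is a semisimple $\Gal(k')$-module with commutant $\End(B)/\ell$. So for large $\ell$ the reductions $\overline V_i$ are irreducible on all open subgroups of index at most $2e$.

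On $T_3B$ all eigenvalues are $\equiv1\pmod 3$, so they generate a torsion-free group. Hence the $3$-adic monodromy group is connected. By Chebotarev's theorem, there are infinitely many places of good reduction at whose Frobenius distinct weights of this group take distinct values. Let $\cC$ be the class of such a Frobenius element, and $\chi$ the minimal polynomial of the Frobenius endomorphism. Its roots are simple and have absolute value greater than $1$, so (1) holds.

The characteristic polynomials of $\cC$ on the $V_i$ lie in $F[X]$ and do not depend on the place of $F$. They are pairwise distinct, and each has a simple root, given by the highest weight. Both facts persist modulo large $\ell$.

Let $G'$ be the normal subgroup generated by $\cC$. By Clifford's theorem, $V_i$ is semisimple over $G'$. Each isotypic component has a stabiliser of index at most $2e$, so there is only one. The simple root then makes $V_i$ irreducible over $G'$, and the $V_i$ remain pairwise non-isomorphic. Hence $G'$ spans $\prod_i\End V_i$. In the same way it spans $\prod_i\End\overline V_i$ for large $\ell$. These products are the commutants of $\End B$, so (2) follows from Nakayama's lemma.
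\end{proof}

\begin{lemma}\label{l.step}
Let $p$ and $\cC$ be as above. If $z$ has order prime to $p$ modulo $B(k)$, then $h_{\tau z}(\xi)\ll h_z(\xi)$ for all $\tau\in\cC$.
\end{lemma}
\begin{proof}
The polynomial $f=(X-1)\chi$ satisfies $f(\tau)z=0$. Give $W=\omega\otimes\kb[X]/(f)$ the norms $\|\cdot\|_w$ for which the basis $1,X,X^2,\dots$ of $\ZZ[X]/(f)$ is orthonormal. For finite $w$, let $\|\cdot\|'_w\geq\|\cdot\|_w$ have as unit ball the kernel of
$$\Lambda\otimes\Ob[X]/(f)\to\Omega_v,\qquad\xi'\otimes g\mapsto(g(\tau)z)^*\xi'.$$
For infinite $w$ put $\|\cdot\|'_w=\|\cdot\|_w$. Let $h'$ be the resulting height.

Put $u_j=\tau^j\xi\otimes X^j$. Since $h_{\tau^jz}(\tau^j\xi)=h_z(\xi)$, we have $h'(u_j)\leq h_z(\xi)+O(1)$ for $j\leq\dim W$. The $u_j$ are the iterates of $u_0$ under a semilinear map, so their span has a basis $u_0,\dots,u_{s-1}$. Choose $n\geq 1$ with $\tau^n\xi=\xi$. Then $X^nu_j=u_{j+n}$, so the span is stable under $X^n$. By Lemma~\ref{l.frob}(1), $X$ is a polynomial in $X^n$ modulo $f$. Hence the span contains $u=\xi\otimes X$.

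Cramer's rule at finite places, and Hadamard's inequality at infinite ones, give
$$\|u\|'_w\leq\|u\|_w\,\frac{\|u_0\|'_w\cdots\|u_{s-1}\|'_w}{\|u_0\wedge\dots\wedge u_{s-1}\|_w}.$$
Take logarithms and sum over $w$. The height of the wedge product is bounded below, and $h'(u)=h_{\tau z}(\xi)$.
\end{proof}

\begin{lemma}\label{l.module}
Let $H_z$ be the finite group generated by the points $\gamma z-z$, $\gamma\in\Gal(k)$. Then $o(H_z)\ll h_z(\xi)$.
\end{lemma}
\begin{proof}
Take two primes from Lemma~\ref{l.frob}, and split the class of $z$ into its $p$-part and its prime-to-$p$ part. This reduces us to the case where $z$ has order prime to $p$. Write $\langle Q\rangle$ for the Galois module generated by $Q$. We claim that, for a torsion point $Q$ of order prime to $p$,
\begin{equation}\label{e.tors}
o(\langle Q\rangle)\ll h_Q(\xi).
\end{equation}

Put $n=4e^2$, and choose $\tau_1,\dots,\tau_n\in\cC$ independently at random. Let $\ell$ be a prime at which the index in Lemma~\ref{l.frob}(2) is $1$. Some $n$ elements of $\cC$ span the same subspace of $\mathfrak A_\ell/\ell$ as $\cC$, and so do their conjugates by any one element. Hence a random element of $\cC$ avoids a given proper subspace of this span with probability at least $1/n$. So the $\tau_i$ span it with probability at least $n^{-n}$. In that event the words $\gamma$ of length at most $n$ in the $\tau_i$ span $\mathfrak A_\ell$. Thus
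$$o_w(\langle Q\rangle)\leq n^n\,\mathbb E\sum_\gamma o_w(\gamma Q)\qquad(w\mid\ell).$$
For the finitely many other $\ell\neq p$, a fixed finite set of words in $\cC$ spans a subgroup of finite index. This gives a similar bound with an error $O(1)$. Summing over $w$ and iterating Lemma~\ref{l.step} proves \eqref{e.tors}.

Now let $Q=\gamma z-z$, $\tau\in\cC$ and $\tau'=\gamma^{-1}\tau\gamma$. Then
$$(\tau-1)Q=\gamma(\tau'-1)z-(\tau-1)z,\qquad\chi(1)Q\in\ZZ[\tau](\tau-1)Q.$$
Apply \eqref{e.tors} to $(\tau-1)z$ and $(\tau'-1)z$, and use Lemma~\ref{l.step}. We get $o(\langle\gamma z-z\rangle)\ll h_z(\xi)$, uniformly in $\gamma$. If $o_w(H_z)>0$, the $\gamma$ with $o_w(\langle\gamma z-z\rangle)<o_w(H_z)$ form a proper subgroup. So $o(H_z)$ is at most twice the average of $o(\langle\gamma z-z\rangle)$.
\end{proof}

The next lemma is essentially due to Fontaine \cite{Fo}.

\begin{lemma}\label{l.font}
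There are $\epsilon_v\geq0$, equal to $(\log\ell)/(\ell-1)$ for almost all $v$, such that
$$\|\xi\|_w\leq\exp(\epsilon_v)\,\|\varphi^*\xi\|_{\ker\varphi,w}$$
for all $\xi$, all isogenies $\varphi\in\End B$ and all $w\mid v$.
\end{lemma}
\begin{proof}
If $\varphi\psi=[n]$, then $\|n\xi\|_{B[n],w}\leq\|\varphi^*\xi\|_{\ker\varphi,w}$. So it suffices to show that $o_w(B[\ell^n])\geq n\log\ell-\epsilon_v$. Fontaine proves that the pairing induces a surjection $T_\ell B\otimes\CC_\ell\to\Lie B\otimes\CC_\ell(1)$. This gives some $\epsilon_v$ for each $v$.

For almost all $v$, the prime $\ell$ is odd and unramified in $k$, $\mathcal B$ is an abelian scheme at $v$, and $\Lambda\otimes O_v$ is its module of invariant forms. Then $\Omega_v[\ell]$ is free of rank one over $\Ob/\ell$, and $d\log\zeta_\ell$ is $\varpi$ times a generator, where $|\varpi|=\ell^{-1/(\ell-1)}$.

Let $Q\in B[\ell]$ and $Q'\in B^\vee[\ell]$. Let $\alpha(Q')\in\Lambda\otimes\Ob/\ell$ be the pull-back of $dX/X$ under the Weil pairing with $Q'$, and define $\alpha(Q)$ likewise. The Leibniz rule gives
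$$d\log(Q,Q')=Q^*\alpha(Q')+Q'^*\alpha(Q).$$
Lift to $\Ob$ the square matrix with rows $(Q^*,\alpha(Q))$, for $Q$ in a basis of $B[\ell]$, and call it $M$. The identity says that $MM'$ is $\varpi$ times an invertible matrix, for some integral $M'$. So $\varpi M^{-1}$ is integral. Hence an integral form killed by all $Q^*$ is divisible by $\ell/\varpi$. This gives $o_w(B[\ell])\geq\log\ell-\epsilon_v>0$, and each further division by $\ell$ adds $\log\ell$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.conormal}]
The $k$-isogeny class of $B$ is finite \cite{Fa83}. So there is an isogeny $\varphi:B\to B/H_z\to B$ with $m_0\ker\varphi\subset H_z$, for a fixed integer $m_0$. Away from $m_0N$, the map $\varphi^*$ is an automorphism of $\Lambda$. At the other finite places, Lemma~\ref{l.font} gives
$$\|(\varphi^*)^{-1}\xi\|_w\leq\exp(\epsilon_v)\,|m_0|_w^{-1}\|\xi\|_{H_z,w}.$$
Let $h''$ be the height of $\xi$ for the lattice $\varphi^*\Lambda$ and the fixed Hermitian norms. Lemma~\ref{l.module} gives $h''\ll h_z(\xi)+\log\log3N$.

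Let $\lambda_1$ be the first minimum of $\varphi^*\Lambda$. By transference, the dual space is spanned by $O_k$-linear forms $\varphi^*\Lambda\to O_k$ of norm $O(1/\lambda_1)$. One of them is non-zero on $\xi$, so the product formula gives $\log\lambda_1\leq h''+O(1)$.

Finally, fix an embedding of the right $\End(B)$-module $\Lambda$ in some $\End(B)^s$. It takes $\varphi^*\Lambda$ into $(\End(B)\varphi)^s$. Let $\psi$ be a non-zero coordinate of a shortest vector. It kills $H_z$, so $\psi z\in B(k)$.
\end{proof}

\section{Homotheties and auxiliary functions}\label{s.aux}

Suppose that Theorem~\ref{t.height} fails. Then there is a sequence of points $x\in\Gamma_A$, with lifts $y\in Y(k_\infty)$, such that
$$\hh(x)+1=o(\log[k(x):k])$$
and each proper closed subset contains only finitely many terms. We suppress the index and pass to subsequences freely.

Enlarge $k$ and replace $Y$ by a component of a pull-back along an isogeny. We may then assume that $A$ is a product of geometrically simple factors, any two equal or geometrically non-isogenous, with endomorphisms and $3$-torsion defined over $k$.

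We use a theorem of Serre, which extends one of Bogomolov \cite{Bo}. For any abelian variety over $k$, there is $c_1\geq1$ such that every $c_1$-th power in $\hat\ZZ^\times$ is the scalar by which some element of $\Gal(k)$ acts on all torsion points \cite[Th\'eor\`eme 3]{Wi}.

\begin{lemma}\label{l.split}
There are integers $c,c_0\geq1$ and $\sigma_0\in\Gal(k_\infty/k)$ such that every torsion point fixed by $\sigma_0$ is killed by $c_0$, and the following hold after replacing $(x,y)$ by a conjugate.
\begin{enumerate}
\item We have $x=x_0+P$, where $\sigma_0x_0=x_0$, $P$ is torsion of order $N$, and $x_0$ has order $O(N^2)$ modulo $A(k)$.
\item For each $a=b^c$ with $b\nmid N$ prime, some $\sigma_a\in\Gal(k_\infty/k)$ fixes $x_0$ and acts as $a$ on the torsion of order prime to $b$.
\item The points $\sigma_ay$ together generate a field of degree $N^{O(1)}$.
\end{enumerate}
In particular $N\to\infty$ and $\hh(x)=o(\log N)$.
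\end{lemma}
\begin{proof}
Put $J=A\times A'$, $\cG=\Gal(k_\infty/k)$ and $V=\Gal(k_\infty/k^{\mathrm{ab}}(J_{\mathrm{tors}}))$. The Kummer map embeds $V$ in $\Hom(J(k)\otimes\QQ/\ZZ,J_{\mathrm{tors}})$, a free $\hat\ZZ$-module of finite rank. An element acting on $J_{\mathrm{tors}}$ as a scalar is central modulo $V$, and acts on $V$ by the same scalar.

By Serre's theorem we can choose such an element $\sigma_0$ whose scalar $u_0$ has $u_0-1$ dividing a positive integer $c_0$. Let $\cG_0$ be its centraliser. The conjugates of $\sigma_0$ lie in $V\sigma_0$, and $V/(u_0-1)V$ is finite. So $V\cG_0$ has finite index in $\cG$. Also $V\cap\cG_0$ is trivial, so scalar elements of $\cG_0$ are central in $\cG_0$.

If $g\in\cG_0$ and $\sigma_0x_0=x_0$, then $c_0(gx_0-x_0)=0$. Hence a fixed power of any scalar element of $\cG_0$ fixes all such $x_0$. So there is $c$ such that each $c$-th power in $\hat\ZZ^\times$ is the scalar of a central element of $\cG_0$ fixing all such $x_0$. Apply this to the unit equal to $b$ away from $b$ and to $1$ at $b$. This defines $\sigma_a$.

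To decompose $x$, solve $(u_0-1)P=\sigma_0x-x$ in $A_{\mathrm{tors}}$. Conjugating $x$ by $V$ lets us keep $x_0$ and move $P$ through a coset of $H_0=\{gx_0-x_0\mid g\in V\}$. Choose $P$ of maximal order $N$ in this coset. Then $H_0$ has exponent $n\leq N^2$, and $c_0nx_0$ is fixed by the open subgroup $V\cG_0$. The Mordell--Weil theorem now gives (1). It follows that $[k(y):k]\ll N^{O(1)}$, so $N\to\infty$.

Let $\cG_y$ be the stabiliser of $y$. Each $\sigma_a$ normalises $V\cap\cG_y$ and centralises $\cG_0\cap\cG_y$. So these groups fix every $\sigma_ay$. They generate a subgroup of index $O([k(y):k]^2)$, which gives (3).
\end{proof}

Call an integer or a homomorphism \emph{small} if its size is $N^{o(1)}$.

\begin{lemma}\label{l.coset}
Let $z$ run through a sequence in $\Gamma_A$. There are a fixed product $B$ of factors of $A$, a small $\iota:B\to A$ with finite kernel, a small integer $m\geq 1$ and $z'\in\Gamma_B$ such that
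\begin{enumerate}
\item $mz'$ is the projection of $z$ to $B$, and $m(z-\iota z')\in A(k)$;
\item for some fixed $\eta>0$, every non-zero $\psi:B\to A$ with $\psi z'\in A(k)$ has $\|\psi\|\geq N^\eta$.
\end{enumerate}
\end{lemma}
\begin{proof}
Start with $B=A$ and $z'=z$. If (2) fails, then along a subsequence there is a small non-zero $\psi$ with $\psi z'$ rational. Compose it with a projection and a small isogeny. We may then write $B=A_1\times B'$ with $A_1$ simple, and $\psi=([m_1],\psi'):B\to A_1$ with $m_1\geq1$.

Write $z'=(z_1,z_2)$, choose $z''$ with $m_1z''=z_2$, and put $\iota'=(-\psi',[m_1]):B'\to B$. Then $m_1(z'-\iota'z'')=(\psi z',0)$ is rational. Replace $(B,\iota,m,z')$ by $(B',\iota\iota',mm_1,z'')$ and repeat. The dimension drops at each step.
\end{proof}

Applying this to $x_0$ and to $P$, we get
$$x_0=t_0+\iota_0Q_0,\qquad P=t_1+\iota_1Q_1,\qquad Q_i\in\Gamma_{B_i}.$$
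Here $t_1$ and $Q_1$ are torsion, and $B_1\neq0$ because $P$ has order $N$. From now on $B=B_0\times B_1$, $e=\dim B$, $z=(Q_0,Q_1)$ and $\iota=\iota_0\times\iota_1:B\to A^2$.

Suppose that $\psi_0Q_0+\psi_1Q_1\in A(k)$. The point $mQ_0$ is fixed by $\sigma_0$, so $c_0m\psi_1Q_1=0$. Now use Lemma~\ref{l.coset}(2), for $Q_1$ if $\psi_1\neq0$ and for $Q_0$ otherwise. It shows that a non-zero $(\psi_0,\psi_1)$ has norm at least a fixed power of $N$. So Theorem~\ref{t.conormal} gives a fixed $\eta>0$ with
\begin{equation}\label{e.neg}
h_z(\xi)\geq\eta\log N\qquad\text{for all }0\neq\xi\in\omega\otimes\kb .
\end{equation}

Let $\cL$ be a high power of a symmetric ample bundle on $A$, rigidified at the origin. We take $\hh$ to be its height. Let $s=(s_i)$ be a basis of its sections. We may assume that the embedding is projectively normal, and that $Y$ is birational to
$$G(s;Z)=Z^q+g_1(s)Z^{q-1}+\dots+g_q(s)=0,$$
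where $g_j$ is a form of degree $j$ over $O_k$. Let $\delta(s)$ be the discriminant of $G$. We may assume that $\delta(x)\neq0$.

By Yamanoi \cite{Ya}, on a smooth projective variety of general type and maximal Albanese dimension, the images of non-constant rational maps from abelian varieties lie in a proper closed subset. So we may also assume that no such image in $Y$ passes through $y$ or its conjugates.

We need one counting fact. On a fixed abelian variety of dimension $e'$,
\begin{equation}\label{e.count}
\text{a divisor $D$ contains $O(a^{2e'-2}\deg D)$ points of any fibre of $[a]$.}
\end{equation}
To see this, intersect $D$ with the pull-backs under $[a]$ of $e'-1$ general hyperplanes through the image point.

Put $E_i=t_i+\iota_iB_i$. By \eqref{e.count} on $B$, there is $(x',t')\in E_0\times E_1$, differing from $(t_0,t_1)$ by a torsion point of small order, with $\delta(x'+t')\neq0$. Choose a small $m$ such that $t_0,t_1,x',t'$ lie in $[m]^{-1}A(k)$. The field $k_0=k([m]^{-1}A(k))$ has small degree.

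We now fix $\varepsilon_1>0$ and then $\varepsilon>0$. Both will be taken small in terms of $\eta$ at the end. By Dirichlet's theorem in $A(k)\otimes\mathbb R$, there are $m_2\leq N^{\varepsilon_1}$ and $t\in[m_2]^{-1}A(k)$ such that $x_1=x_0-t$ satisfies $\hh(x_1)\leq N^{-\varepsilon_2}$. Here $\varepsilon_2>0$ depends only on $\varepsilon_1$ and the rank of $A(k)$.

Put $K=k([mm_2]^{-1}A(k))$. This field is Galois over $k$, of degree $(mm_2)^{O(1)}$, and unramified outside $mm_2$ and the bad primes. So its different divides an integer
$$d_K\leq N^{O(\varepsilon_1)}.$$

Put $X=N^\varepsilon$, $b_0=\lceil X^{c+1}\rceil$ and $\lambda=b_0^2$. We take $\varepsilon$ so small that
\begin{equation}\label{e.small}
\lambda\,\hh(x_1)\leq1.
\end{equation}
By the pigeonhole principle there is a set $\cA$ of integers $a=b^c$, with $b\nmid N$ prime in $[X,2X]$, such that $X^{1/2}\leq|\cA|\leq X$ and all $\sigma_a$ have the same restriction $\bar\sigma$ to $k_0$.

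By the theorem of the cube and projective normality, there are biquadratic forms $\beta_{ij}$ over $O_k$ with
$$s_i(u+u')\,s_j(u-u')=\beta_{ij}(s(u),s(u')),$$
up to a common constant. Scale $s(t)$ so that one coordinate is $1$. For $(u,u')\in A^2$ put
$$s^{(a)}_i=\beta_{ij}\bigl((\beta_{lj'}(s(u),s(au')))_l,\;s(t)\bigr).$$
Here $j,j'$ are chosen so that $s^{(a)}\neq0$ at the point $\bx=(x_1,P)$. The $s^{(a)}_i$ are sections of $\cL^4\boxtimes\cL^{4a^2}$, and they are homogeneous coordinates of $t+u+au'$. At $\bx$ this point is $\sigma_ax$.

Put $\delta_a=\delta(s^{(a)})$. Let $F_a$ be the germ at $\bx$ of the root of $G(s^{(a)};Z)$ that corresponds to $\sigma_ay$. We turn sections into functions by dividing by powers of two coordinates, one on each factor of $A^2$, that are non-zero at $\bx$. Let $s_\circ$ be the product of these two coordinates.

We restrict everything to the coset $E=(E_0-t)\times E_1$, which contains $\bx$ and is defined over $K$. Let $R_n\subset K(E)$ be the image of $H^0(A_K^2,\cL^n\boxtimes\cL^n)$. Then $R=\bigcup R_n$ is the ring of a smooth affine neighbourhood of $\bx$ in $E$, and $\dim R_n\sim(\deg E)n^e/e!$.

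The functions $F_a$ are integral over $R$. By Lemma~\ref{l.split}, the point $\bx$ and their Taylor coefficients are defined over an extension of $K$ of degree at most $N^{C_0}$, with $C_0$ fixed.

\begin{lemma}\label{l.indep}
For large $N$ the following hold.
\begin{enumerate}
\item The square-free monomials in the $F_a$, $a\in\cA$, are linearly independent over $K(E)$.
\item The splitting field $\mathcal M$ over $K(E)$ of all the $G(s^{(a)};Z)$ has a field of constants of degree at most $q!$ over $K$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) By taking terms of lowest order along $\{x_1\}\times E_1$, we may restrict to this slice. We parametrise it by $u\mapsto(x_1,P+\iota_1u)$, $u\in B_1$, and work over $\kb$.

Pull $Y$ back along $u\mapsto\sigma_ax+\iota_1u$, and let $Y_a\to B_1$ be the normalised component through $\sigma_ay$. It is ramified, since otherwise it would be an abelian variety with a finite map to $Y$ through $\sigma_ay$. Its branch locus lies in a divisor $D_a$ of small degree, cut out by $\delta$.

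The pull-back $[a]^*Y_a$ is irreducible, because its number of components is a power of $b$ and is at most $q$. Its function field is generated by $F_a$. It is branched at every point of some fibre of $[a]$.

For $a'\neq a$ in $\cA$, the map $[a']$ takes this fibre bijectively to another fibre of $[a]$. By \eqref{e.count}, at most a proportion $a^{-2}N^{o(1)}$ of its points lie in $[a']^{-1}D_{a'}$. Since $|\cA|\leq X\leq a$, some point lies in none of these divisors. So $F_a$ is not in the field generated by the other $F_{a'}$, and (1) follows.

(2) Each $\sigma_a$ fixes $x_0$, and so preserves $E_0$. Thus $(\bar\sigma x'-t,t')\in E(K)$. Every map $(u,u')\mapsto t+u+au'$ sends this point to $\bar\sigma(x'+t')$, where $\delta\neq0$. So all the pulled-back covers are \'etale there, with the same fibre. The constants of $\mathcal M$ embed in the splitting field of that fibre.
\end{proof}

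Fix $r=\lceil3C_0/\varepsilon\rceil$, so that $\binom{|\cA|}{r}\geq N^{C_0}$ for large $N$. Each monomial below involves only $r$ of the $F_a$. This keeps the cost of their branch loci bounded independently of $|\cA|$.

For a family $\cS$ of $r$-element subsets of $\cA$ and integers $n,T$, let $U$ be the $K$-span of the restrictions to $E$ of the germs
\begin{equation}\label{e.mono}
\Theta=\Theta_0\prod_{a\in S}\delta_a^{2T}F_a^{i_a}\qquad(S\in\cS\cup\{\emptyset\},\ 0\leq i_a<q).
\end{equation}
Here $\Theta_0$ is any global section on $A_K^2$ such that $\Theta$ is a section of $\cL^{4n}\boxtimes\cL^{4n}$. Let $U^j\subset U$ be the subspace vanishing at $\bx$ to order at least $j$.

\begin{lemma}\label{l.space}
There is $\kappa=\kappa(q,r,e)>0$ with the following property. For each large $N$ there are $\cS$ and arbitrarily large $n,T$ with
$$n\leq\lambda T,\qquad U^{T+1}=0,\qquad\dim U^{\lceil T/6\rceil}\geq\kappa\dim U>0.$$
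\end{lemma}
\begin{proof}
In this proof $N$ is fixed and $n\to\infty$. The terms $O(1)$ may depend on $N$. For a family $\cS$, put
$$\cF_\cS=K(E)+\sum_{S\in\cS}K(E)(F_a:a\in S),\qquad W_\cS(n)=\sum R_n\prod_{a\in S}F_a^{i_a},$$
where the last sum is over the indices in \eqref{e.mono}. Let
$$\mu(\cS)=\limsup_{n\to\infty}\frac1n\max\{\ord_\bx\Psi\mid0\neq\Psi\in W_\cS(n)\}.$$
We use three facts.
\begin{enumerate}
\item[(a)] If $\cF_\cS$ generates a field of degree $D$ over $K(E)$, then $\mu(\cS)\leq D\mu(\emptyset)<\infty$. Indeed, the norm of $\Psi\in W_\cS(n)$ lies in $R_{Dn+O(1)}$, and its quotient by $\Psi$ is integral over $R$.
\item[(b)] If $\cS'\subset\cS$, a fixed non-zero element of $R$ multiplies $W_\cS(n)\cap\cF_{\cS'}$ into $W_{\cS'}(n+O(1))$. To see this, clear denominators in a projection $\cF_\cS\to\cF_{\cS'}$.
\item[(c)] The family of all $r$-element subsets has $\mu\geq1$. Indeed, $\dim W_\cS(n)\geq N^{C_0}\dim R_n$ by Lemma~\ref{l.indep}(1), while vanishing to order $j$ imposes at most $N^{C_0}\binom{j+e-1}{e}$ conditions over $K$.
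\end{enumerate}

Choose $\cS$ minimal with $\mu:=\mu(\cS)>1/\lambda$. It may be empty. For arbitrarily large $n$, take $0\neq\Psi\in W_\cS(n)$ of order at least $(\mu-o(1))n$. By (b) and minimality, $\Psi\notin\cF_{\cS'}$ for any $\cS'\subsetneq\cS$.

Let $\cD\subset\cF_\cS$ be the $K(E)$-span of all derivatives of $\Psi$. We may assume that its dimension $\rho$ does not depend on $n$. Multiply the invariant vector fields on $E$ by a suitable non-zero element of $R$ vanishing at $\bx$. They then send $W_\cS(n)$ into $W_\cS(n+O(1))$ and do not lower orders. So $\cD$ has a basis $\Psi_1,\dots,\Psi_\rho\in W_\cS(n+O(1))$ whose orders are at least $(\mu-o(1))n$.

We claim that
\begin{equation}\label{e.rank}
|\cS|\leq q!\,\rho.
\end{equation}
A finite Galois extension of $\kb(E)$ is a semisimple differential module, corresponding to the regular representation. So, by Lemma~\ref{l.indep}(2), a simple differential module $M$ occurs in $\mathcal M\otimes_K\kb$ at most $q!\dim M$ times. For each $S\in\cS$, some $M$ occurring in $\cD\otimes_K\kb$ has a larger isotypic part in $\cF_\cS\otimes_K\kb$ than in $\cF_{\cS\setminus\{S\}}\otimes_K\kb$. A given $M$ can serve for at most $q!\dim M$ sets $S$. Summing over $M$ proves \eqref{e.rank}.

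Next we claim that $\mu\leq C(q,r)/\lambda$ if $\cS\neq\emptyset$. If $\rho\leq q^r$, this follows from \eqref{e.rank} and (a), since $\mu(\emptyset)\leq1/\lambda$. Otherwise remove one set from $\cS$ to get $\cS'$. The codimension of $\cF_{\cS'}$ in $\cF_\cS$ is at most $q^r$. By Cramer's rule, a non-trivial combination of $\Psi_1,\dots,\Psi_{q^r+1}$ with coefficients in $R_{q^rn+O(1)}$ lies in $\cF_{\cS'}$. Then (b) gives $\mu\leq(q^r+1)\mu(\cS')\leq(q^r+1)/\lambda$.

Put $T=\lceil5\mu n\rceil$. Then $n\leq\lambda T$. Also $U^{T+1}=0$ for large $n$, because $U\subset W_\cS(4n)$.

Let $\Delta$ be the product of the $\delta_a$ for $a\in\bigcup\cS$. It is $1$ if $\cS$ is empty, and otherwise has degree $O(X^{2c+1})$ on each factor. Since $\lambda\geq X^{2c+2}$, the last claim gives $\Delta^{2T}\in R_n$ once $N$ is large. Therefore
$$\bigoplus_{i=1}^\rho\Delta^{2T}R_n\Psi_i\subset U^{\lceil T/6\rceil}.$$
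On the other hand, $\dim U\leq(1+q^r|\cS|)\dim R_{4n+O(1)}$. By \eqref{e.rank}, we can take $\kappa=5^{-e}(1+q^rq!)^{-1}$.
\end{proof}

\section{Local estimates and the proof of Theorem~\ref{t.height}}\label{s.loc}

Take $U$ as in Lemma~\ref{l.space}, with $T$ large in terms of $N$. The map $u\mapsto(t_0-t,t_1)+\iota u$ from $B$ to $E$ is \'etale and sends $z$ to $\bx$. So $\Phi\in U^j$ has a term of degree $j$ at $z$, which we denote by
$$\Phi_j\in\Sym^j(\omega\otimes\kb).$$
Let $\|\Phi_j\|_{z,w}$ be its supremum on the unit ball of the norm dual to $\|\cdot\|_{z,w}$.

\begin{lemma}\label{l.local}
There are a basis $\theta_1,\dots,\theta_M$ of $U$ and real numbers $\alpha_w,\alpha'_w$ such that every non-zero $\Phi=\sum c_i\theta_i\in U^j$ satisfies
$$\log\|\Phi_j\|_{z,w}\leq\log\|(c_i)\|_w+T\alpha_w+j\alpha'_w,$$
and
$$\sum_w\alpha_w\leq O_r(\hh(x)+1),\qquad\sum_w\alpha'_w\leq C_1(\varepsilon+\varepsilon_1)\log N.$$
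Here $\|(c_i)\|_w$ is the maximum norm at finite places and the $\ell^1$-norm at infinite ones. The constants do not depend on $N$ or $T$, and $C_1$ does not depend on $\varepsilon$, $\varepsilon_1$ or $r$.
\end{lemma}
\begin{proof}
By Castelnuovo--Mumford regularity \cite{Mu}, for $l\geq(\dim A+2)\lambda$ we have
$$H^0(\cL^l)=\sum_i[b_0]^*s_i\cdot H^0(\cL^{l-\lambda}).$$
Since $n\leq\lambda T$, we can choose a basis of $U$ consisting of germs \eqref{e.mono} in which $\Theta_0$ is a product of $O(T)$ coordinates of $u$, $u'$, $b_0u$ and $b_0u'$.

Fix $w$. For $t$, and for each multiple of $u$ or $u'$, let $s_*$ denote a coordinate of largest absolute value at $\bx$. Dividing by it gives \emph{normalised} coordinates. Write a basis germ as $\Theta=\Theta'\Theta''$, where $\Theta'$ is the same expression in normalised coordinates. Then $\Theta''$ is a product of $O_r(T)$ of the $s_*$.

Give $\cL$ its canonical metrics $\|\cdot\|_w$, for which the isomorphisms $[b]^*\cL\cong\cL^{b^2}$ are isometries. We shall prove the inequality of the lemma with
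\begin{equation}\label{e.alpha}
T\alpha_w=O_r(T)\,\bigl(\gamma_w+\log\max_i|s_i(t)|_w\bigr)-4n\log\|s_\circ(\bx)\|_w,
\end{equation}
where $\gamma_w\geq0$ and $\sum_w\gamma_w=O(1)$. The sum of \eqref{e.alpha} over $w$ is $O_r(T)(\hh(t)+1)+4n\hh(x_1)$. By \eqref{e.small} this is $O_r(T)(\hh(x)+1)$, as required.

\smallskip\noindent\emph{Infinite places.}
Use linear coordinates on $\Lie B$, and put $\varrho=X^{-c-2}$. On power series truncated after degree $T$, use the submultiplicative norm $\sum_I|a_I|\varrho^{|I|}$. For all multipliers $b$ that occur, $b\|\iota\|\varrho\to0$. So the normalised coordinates have norm $O(1)$.

Consider normalised $\delta_a$ and $F_a$ as functions of the pair $(u,au')$, and let $\delta_0>0$ be the absolute value of $\delta_a$ at the base point. On a ball of radius $\gg\delta_0$ we have $\delta_0/2\leq|\delta_a|\leq2\delta_0$, so $F_a$ is holomorphic and bounded there. By Cauchy's inequality, the Taylor coefficients of $\delta_a^{2T}F_a^{i_a}$ of degree $l\leq T$ are at most $O(1)^T\delta_0^{2T-l}\leq O(1)^T$. Hence $\Theta'$ has norm at most $\exp(O_r(T))$.

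In exponential coordinates at $\bx$, the bundle $\cL^{4n}\boxtimes\cL^{4n}$ has a holomorphic frame of norm $\exp(-nH)$, for a fixed Hermitian form $H$. We have $n\|\iota\|^2\varrho^2\leq T$. So in this frame, Cauchy's inequality bounds the norm of $\Theta''$ by $(O(1)\max_i|s_i(t)|_w)^{O_r(T)}$. Passing to the frame $s_\circ^{4n}$ multiplies the term of lowest degree by a number of absolute value $\|s_\circ(\bx)\|_w^{-4n}$. This gives \eqref{e.alpha}, with $\alpha'_w=O(\log X)$.

\smallskip\noindent\emph{Finite places: the rings.}
Let $d$ be a sufficiently divisible positive integer, depending only on $A$, $B$ and the fixed equations. Let $K_v$ be the completion of $K$ below $w$, with ring of integers $O$. Write $O_w=O[\zeta]$, and let $g$ be the minimal polynomial of $\zeta$. Put
$$\cR=K_v[W_0,\dots,W_e]/(g(W_0),W_1,\dots,W_e)^{T+1}.$$
This is an Artin local ring with maximal ideal $\mathfrak n$ and residue field $L_w$, so it is canonically an $L_w$-algebra. Write $f(0)$ for the residue of $f\in\cR$.

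For an integer $\nu\geq1$, let $\cR_\nu$ be the $O$-algebra generated by $W_0$, $g/\nu$ and $W_1/\nu,\dots,W_e/\nu$. Put $J_\nu=\cR_\nu\cap\mathfrak n$. Then $\cR_\nu/J_\nu=O_w$ and $d^{-1}J_\nu\subset J_{\nu d}$. We have
\begin{equation}\label{e.div}
f_1,f_2\in\cR_\nu,\quad|f_1(0)|\leq|f_2(0)|,\quad|d|\leq|f_2(0)|\quad\Longrightarrow\quad f_1/f_2\in\cR_{\nu d}.
\end{equation}
Indeed, $f_2$ divides an element of $d+J_\nu$, so $d/f_2\in\cR_{\nu d}$. Also $f_1\in f_2\cR_\nu+J_\nu$.

If $w\nmid d$, let $\varpi$ be a uniformiser of $K_v$. If $w\mid d$, let $\varpi\in O[W_0]$ lift a uniformiser of $L_w$. Let $\cU_\nu$ be the group generated by $\varpi$ and $\cR_\nu^\times$. An element $f\in\cU_\nu$ with $|f(0)|\leq1$ lies in $\cR_\nu$. By \eqref{e.div}, an element $f\in\cR_\nu$ with $|f(0)|\geq|d|$ lies in $\cU_{\nu d}$. In particular $K_v^\times\subset\cU_d$.

Call a projective point over $\cR$ \emph{$\nu$-integral} if its normalised coordinates lie in $\cR_\nu$. By \eqref{e.div} and the Nullstellensatz, each of finitely many fixed morphisms, such as addition, takes $\nu$-integral points to $\nu d$-integral points.

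\smallskip\noindent\emph{Finite places: lifting $z$.}
We claim that $z$ lifts to a $d^2$-integral point $\tilde z\in B(\cR)$ with the following property. If $\xi\in\omega\otimes L_w$ pulls back into the lattice $O_wg+\sum_{i\geq1}O_wW_i$ of $\mathfrak n/\mathfrak n^2$, then
\begin{equation}\label{e.lift}
\|\xi\|_{z,w}\leq|d\,d_K|_w^{-1}.
\end{equation}

Work in an affine chart of $\mathcal B$ containing $z$. Since $B$ is smooth, some Jacobian minor of size equal to the codimension has absolute value at least $|d|$ at $z$. Let $Z_1,\dots,Z_e$ be the coordinates not involved in this minor. Write $Z_i(z)=p_i(\zeta)$ with $p_i\in O[W_0]$, and set $Z_i(\tilde z)=p_i(W_0)+W_i$.

Lift the other coordinates to $O[W_0]$. The equations of $B$ then take values in $J_1$, and $d$ times the inverse Jacobian has entries in $\cR_d$. So Newton's iteration corrects these coordinates by elements of $dJ_{d^2}$. This defines $\tilde z$.

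Write $\xi=\sum a_i\,dZ_i$ at $z$. Its pull-back is
$$\sum_ia_i\Bigl(W_i+\frac{p_i'(\zeta)}{g'(\zeta)}\,g\Bigr).$$
If this lies in the lattice, then $a_i\in O_w$ and $\sum a_i\,d(Z_i(z))=0$ in $\Omega^1_{O_w/O}$. The corresponding differential over $O_k$ is then killed by $d_K$. The integer $d$ kills the cokernel of $\Lambda\otimes\mathcal O_{\mathcal B}\to\Omega^1_{\mathcal B}$, so \eqref{e.lift} follows.

\smallskip\noindent\emph{Finite places: the estimate.}
The homomorphism $\iota$ is a combination of fixed homomorphisms with small coefficients, and $K$-rational points are $1$-integral. By repeated doubling and addition, the image $(\tilde u,\tilde u')\in A^2(\cR)$ of $\tilde z$ and its multiples by $b\leq(2X)^{c+1}$ are all $\nu$-integral, with $\nu=d^{O(\log X)}$.

We first show that $\Theta'\in\cR_\nu$ at this point. The normalised polynomial $G_a=G(s^{(a)};Z)$ is monic over $\cR_\nu$. Let $f\in\cR_\nu$ lift $F_a(0)$, and put $\vartheta=G_a(f)\in J_\nu$ and $\gamma=G_a'(f)\in\cR^\times$. Newton's iteration gives $F_a\in\cR_\nu[\vartheta/\gamma^2]$. The discriminant $\delta_a$ lies in the ideal $(\gamma,\vartheta)$ of $\cR_\nu$. So $\delta_a^{2T}F_a^{i_a}$ is an $\cR_\nu$-combination of terms
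$$\gamma^{2T-l-2l'}\vartheta^{l+l'}\qquad(l,l'\geq0).$$
Such a term is zero if $l+l'>T$, and otherwise lies in $\cR_\nu$.

Next put $\phi_b=s_*(b\tilde u)/s_*(\tilde u)^{b^2}\in\cR^\times$. The quotient $\phi_{b+b'}\phi_{b-b'}/(\phi_b\phi_{b'})^2$ is a constant in $k^\times$ times the largest $\beta_{ij}$, evaluated at normalised coordinates. That value has absolute value at least $|d|$, so the quotient lies in $\cU_{\nu d}$. Since $\phi_0\in k^\times$ and $\phi_1=1$, induction gives $\phi_b\in\cU_{\nu d}$. The same holds for $\tilde u'$. Replace $\nu$ by $\nu d$.

It follows that $\Theta''/(s_*(\tilde u)s_*(\tilde u'))^{4n}\in\cU_\nu$. Its residue has absolute value at most
$$\bigl(|d|_w^{-1}\max_i|s_i(t)|_w\bigr)^{O_r(T)}\,\|s_*(x_1)s_*(P)\|_w^{-4n}.$$
So it lies in $\beta\cR_\nu$, for some $\beta\in K_v^\times$ obeying a bound of the same shape.

Expanding polynomials in $W_0$ in powers of $g$, we see that $\cR_\nu\cap\mathfrak n^j$ maps into
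$$\nu^{-j}\Sym^j\Bigl(O_wg+\sum_{i\geq1}O_wW_i\Bigr)\subset\mathfrak n^j/\mathfrak n^{j+1}.$$
Combine this with \eqref{e.lift}, and pass to the frame $s_\circ^{4n}$. We obtain \eqref{e.alpha}, with $\gamma_w=-\log|d|_w$ and $\alpha'_w=-\log|\nu d\,d_K|_w$. Finally,
$$\sum_w\alpha'_w=O(\log X)+\log d_K,$$
which has the required size.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.height}]
Choose $\varepsilon_1$ and then $\varepsilon$ so that $C_1(\varepsilon+\varepsilon_1)<\eta/3$ and \eqref{e.small} holds. This fixes $r$ and $\kappa$.

By the absolute Minkowski theorem of Roy and Thunder \cite{RT}, there is a basis $\xi_1,\dots,\xi_e$ of $\omega\otimes\kb$ with
$$\sum_ih_z(\xi_i)\leq h_z(\xi_1\wedge\dots\wedge\xi_e)+O(1),$$
where the constant depends only on $e$. By Hadamard's inequality and \eqref{e.neg}, each vector of the dual basis has height at most $-\eta\log N+O(1)$ for the dual norms.

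Let $L/K$ be a finite Galois extension over which everything is defined. Consider the $K$-linear maps $U^j\to L$ that take $\Phi$ to a conjugate over $K$ of a coefficient of $\Phi_j$ in the basis $(\xi_i)$. These maps span the dual of $(U^j/U^{j+1})\otimes_KL$. Extend one of them $L$-linearly to a functional $\varphi$ on $U^j\otimes L$. By Lemma~\ref{l.local}, for large $N$ its operator norms satisfy
\begin{equation}\label{e.func}
\sum_w\log\|\varphi\|_w\leq-\tfrac12\,j\,\eta\log N+T\,O_r(\hh(x)+1).
\end{equation}

For each $j\leq T$, choose from these functionals a basis of the dual of $(U^j/U^{j+1})\otimes L$. Since $U^{T+1}=0$, this gives $M=\dim U$ functionals $\varphi_1,\dots,\varphi_M$. By Lemma~\ref{l.space}, their levels $j$ add up to at least $\kappa MT/6$.

Extend each $\varphi_i$ to $U\otimes L$. The determinant $\det(\varphi_i(\theta_l))$ is a non-zero element of $L$. By triangularity it does not depend on the extensions chosen. So at each place we may compute it with extensions of the same norm. Its absolute value is then at most $\prod_i\|\varphi_i\|_w$, multiplied by $M!$ if $w$ is infinite. The product formula and \eqref{e.func} give
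$$\frac{\kappa\eta}{12}\,MT\log N\leq MT\,O_r(\hh(x)+1)+M\log M.$$

For fixed $N$ we have $M=O(T^e)$. Divide by $MT$ and let $T\to\infty$. We find $\log N\ll\hh(x)+1$ along the sequence. This contradicts Lemma~\ref{l.split}, by which $N\to\infty$ and $\hh(x)=o(\log N)$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BFP} L. Bary-Soroker, A. Fehm and S. Petersen, \emph{Ramified covers of abelian varieties over torsion fields}, J. Reine Angew. Math. 805 (2023), 185--211.
\bibitem{Bo} F. Bogomolov, \emph{Sur l'alg\'ebricit\'e des repr\'esentations $\ell$-adiques}, C. R. Acad. Sci. Paris 290 (1980), 701--703.
\bibitem{Bost} J.-B. Bost, \emph{P\'eriodes et isog\'enies des vari\'et\'es ab\'eliennes sur les corps de nombres}, Ast\'erisque 237 (1996), 115--161.
\bibitem{CDT} F. Calegari, V. Dimitrov and Y. Tang, \emph{The unbounded denominators conjecture}, J. Amer. Math. Soc. 38 (2025).
\bibitem{CDJLZ} P. Corvaja, J. L. Demeio, A. Javanpeykar, D. Lombardo and U. Zannier, \emph{On the distribution of rational points on ramified covers of abelian varieties}, Compos. Math. 158 (2022), 2109--2155.
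\bibitem{DZ} R. Dvornicich and U. Zannier, \emph{Cyclotomic Diophantine problems (Hilbert irreducibility and invariant sets for polynomial maps)}, Duke Math. J. 139 (2007), 527--554.
\bibitem{Fa83} G. Faltings, \emph{Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber Zahlk\"orpern}, Invent. Math. 73 (1983), 349--366.
\bibitem{Fa94} G. Faltings, \emph{The general case of S. Lang's conjecture}, Barsotti Symposium in Algebraic Geometry, Academic Press, 1994, 175--182.
\bibitem{Fo} J.-M. Fontaine, \emph{Formes diff\'erentielles et modules de Tate des vari\'et\'es ab\'eliennes sur les corps locaux}, Invent. Math. 65 (1982), 379--409.
\bibitem{Hi} M. Hindry, \emph{Autour d'une conjecture de Serge Lang}, Invent. Math. 94 (1988), 575--603.
\bibitem{Hr} E. Hrushovski, \emph{The Manin--Mumford conjecture and the model theory of difference fields}, Ann. Pure Appl. Logic 112 (2001), 43--115.
\bibitem{Ka} Y. Kawamata, \emph{Characterization of abelian varieties}, Compos. Math. 43 (1981), 253--276.
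\bibitem{MW} D. Masser and G. W\"ustholz, \emph{Refinements of the Tate conjecture for abelian varieties}, Abelian Varieties (Egloffstein, 1993), de Gruyter, 1995, 211--223.
\bibitem{Mu} D. Mumford, \emph{Varieties defined by quadratic equations}, Questions on Algebraic Varieties, Cremonese, 1970, 29--100.
\bibitem{RT} D. Roy and J. L. Thunder, \emph{An absolute Siegel's lemma}, J. Reine Angew. Math. 476 (1996), 1--26.
\bibitem{Wi} J.-P. Wintenberger, \emph{D\'emonstration d'une conjecture de Lang dans des cas particuliers}, J. Reine Angew. Math. 553 (2002), 1--16.
\bibitem{Ya} K. Yamanoi, \emph{Holomorphic curves in algebraic varieties of maximal Albanese dimension}, Internat. J. Math. 26 (2015), 1541006.
\bibitem{Za} U. Zannier, \emph{Hilbert irreducibility above algebraic groups}, Duke Math. J. 153 (2010), 397--425.
\end{thebibliography}

\end{document}
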